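# A connectedness theorem for torus orbits in positive curvature, and dimension-free rigidity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for an isometric torus action on a closed positively curved manifold $M$, the inclusion of the union of the orbits of dimension at most $r$ is $(r-1)$-connected. We deduce that, in every dimension, an orientable $M$ with $T^8$-symmetry has the Euler characteristic and signature of a sphere or projective space, and proportional Pontryagin numbers. With $T^d$-symmetry, $d\ge 8$, it also has the rational cohomology of that space up to degree $d-6$. Nothing is assumed about Betti numbers or isotropy groups.

## 1. Introduction

Manifolds are closed and connected, curvature means sectional curvature, and cohomology is rational. A manifold is *standard* if it has the cohomology ring of a point, a sphere, $\mathbb{CP}^k$ or $\mathbb{HP}^k$.

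Let a torus $T=T^d$ act effectively and isometrically on an orientable positively curved manifold $M^n$. A central question of the Grove symmetry program is how large $d$ must be for $M$ to resemble a rank one symmetric space.

### Previous results

*Rank growing with the dimension.*

- Following Grove and Searle [GS], Wilking [Wi] classified simply connected $M$ up to homotopy for $d\ge n/4+1$, $n\ge10$. He determined the possible cohomology rings for $d\ge n/6+1$, $n\geq 6000$. Krishnan and Wiemeler [KW] settled $(n,d)=(10,3)$.
- For logarithmic rank, Kennard [Ke] proved four-periodicity in low degrees, and Amann and Kennard [AK] proved $\chi(M)<2^{3(\log_2n)^2}$. For $d\geq\delta n$, their bound is $c(\delta)\,n\log_2 n$.

*Rank independent of the dimension.*

- Kennard, Wiemeler and Wilking [KWW1] proved that fixed point components are standard if $d\ge5$. Nienhaus [Ni] lowered this to $d\ge4$. Nienhaus and Wulle [NW] proved $\chi(M)>0$ for $d\ge3$ and $n$ even.
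- $M$ itself is known to be standard under extra hypotheses. One is the vanishing of the odd Betti numbers, with $n$ even and $d\ge6$ [KWW1, Ni]. Another is that all isotropy groups near a fixed point have an odd number of components, with $d\ge9$ [KWW2].

Dessai [De] asked whether a positively curved spin manifold has constant elliptic genus. For fixed $d$, finitely many coefficients were known to vanish [De, We].

For fixed $d$ and without extra hypotheses, these methods describe the individual fixed point components but do not link them to one another. The possible disconnectedness of the GKM graph is also one of the difficulties in [KW]. Our first theorem supplies the link.

### New results

Let $M_r$ be the union of the orbits of dimension at most $r$.

**Theorem A.** *Let a torus act isometrically on a positively curved manifold $M$. For every $r\ge1$, the inclusion $M_r\to M$ is $(r-1)$-connected.*

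For $r=1$ this is the Berger–Sugahara theorem that $M_1\neq\emptyset$. Theorem A extends it in the way that Wilking's connectedness lemma extends Frankel's theorem. It is sharp: for $T^d$ acting on $S^{2d-1}$ and $r<d$, the set $M_r$ retracts onto the $(r-1)$-skeleton of a $(d-1)$-simplex.

**Theorem B.** *Let $T^d$ act effectively and isometrically on an orientable positively curved manifold $M^n$.*

1. *If $d\ge6$ and $n$ is even, then $\chi(M)-1$ is a positive divisor of $n/2$. In particular, $2\le\chi(M)\le n/2+1$.*
2. *If $d\ge8$, there is $C\in\{S^n,\mathbb{CP}^{n/2},\mathbb{HP}^{n/4}\}$ with the following properties.*
   - (a) *$\chi(M)=\chi(C)$, and the signatures satisfy $\sigma(M)=\pm\sigma(C)$.*
   - (b) *The rings $H^*(M)$ and $H^*(C)$ are isomorphic in degrees $\le d-6$.*
   - (c) *The Pontryagin numbers of $M$ are $\gamma$ times those of $C$ for a rational number $\gamma\ne0$. One can take $\gamma=\pm1$, except possibly when $C=\mathbb{HP}^k$ with $k$ odd.*
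3. *If $d\ge10$, then $H^*(C)$ embeds in $H^*(M)$ as a graded ring.*

**Corollary C.** *The following hold in every dimension.*

1. *A positively curved spin manifold with $T^8$-symmetry has constant elliptic genus.*
2. *No manifold $N\times N$ has a positively curved metric with $T^{10}$-symmetry.*

By contrast, positively curved metrics on $S^2\times S^2$ and $S^3\times S^3$ have recently been announced [BH, GFL].

We do not prove that bounded rank determines the cohomology in the middle degrees. For the whole ring, we obtain the following improvement, over $\mathbb Q$, of Wilking's bound $n/6+1$.

**Theorem D.** *For all sufficiently large $n$, an orientable positively curved $n$-manifold of symmetry rank at least $n/7$ is standard.*

**Sources of ideas.** The function used for Theorem A is the one whose minimum is examined in proofs of the Berger–Sugahara theorem [Su, Mo]. The new points are an index bound at all of its critical points and the resulting Morse theory. Sections 4–6 follow the spirit of [HS, GW, KWW1], but work without equivariant formality. The Sylvester–Gallai theorem is also applied to isotropy weights in [NW]. Section 7 follows the scheme of [Wi]; compare also [KW, §4].

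## 2. Proof of Theorem A

A *face* of a $T$-manifold is a component of the fixed set of a subtorus. The *rank* of a connected $T$-manifold is the dimension of its principal orbits. There are finitely many faces, they are totally geodesic, and $M_r$ is the union of the faces of rank at most $r$. By triangulating the orbit type stratification, we may assume that all faces are subcomplexes.

**Proposition 2.1.** *If $M$ is positively curved and has rank $d\ge2$, then $(M,M_{d-1})$ is $(d-2)$-connected.*

*Proof.* Divide by the kernel of the action, and regard $\mathfrak t$ as a $d$-dimensional space of commuting Killing fields. Put $S=M_{d-1}$. Choose $0\ne\mu\in\mathfrak t^*$ that does not vanish identically on any of the finitely many nonzero isotropy algebras. Define
$$f(p)=\min\{\tfrac12|K(p)|^2:\ K\in\mathfrak t,\ \mu(K)=1\}.$$
Then $f^{-1}(0)=S$. On $M\setminus S$ the form $K\mapsto|K(p)|^2$ is positive definite, so $f$ is smooth there. At points of $S$ the function is continuous, since it is nonnegative and upper semicontinuous.

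*Claim. At each critical point $p\notin S$, the Hessian of $f$ is negative definite on a subspace of dimension at least $d-1$.*

Let $K$ attain the minimum at $p$. Let $A$ be the skew-symmetric map $v\mapsto\nabla_vK$ of $T_pM$, and put
$$U=\{Y(p):Y\in\ker\mu\}.$$
This space has dimension $d-1$. Minimality of $K$ gives $U\subset K(p)^\perp$.

The function $\frac12|K|^2-f$ is nonnegative and vanishes at $p$, so $p$ is a critical point of $|K|^2$. Hence $\langle Av,K\rangle=0$ for all $v$, and $A$ restricts to an endomorphism of $K(p)^\perp$. The preimage of a subspace under an endomorphism has at least the dimension of that subspace. Thus
$$V=\{v\in K(p)^\perp:Av\in U\}$$
has dimension at least $d-1$.

Let $v\in V$ be a unit vector. Choose $Y\in\ker\mu$ with $Y(p)=-Av$, and put
$$c(t)=\exp_p(tv),\qquad \varphi(t)=\tfrac12\,|(K+tY)(c(t))|^2 .$$
Then $f\circ c\le\varphi$, with equality at $t=0$. Since $K$ is a Jacobi field along $c$,
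$$\varphi''(0)=|Av+Y|^2-\sec(v,K)\,|K|^2+2\langle\nabla_vY,K\rangle .$$
The first term vanishes. Since $Y$ is Killing and commutes with $K$,
$$\langle\nabla_vY,K\rangle=-\langle\nabla_KY,v\rangle=-\langle AY,v\rangle=\langle Y,Av\rangle=-|Y|^2 .$$
Therefore
$$\operatorname{Hess}f(v,v)\le\varphi''(0)=-\sec(v,K)\,|K|^2-2|Y|^2<0,$$
which proves the claim.

Let $\varepsilon>0$ be a regular value of $f$. A $C^2$-small perturbation, supported in $\{f>\varepsilon\}$, makes $f$ a Morse function on $\{f\geq\varepsilon\}$ with all indices at least $d-1$. So $M$ is obtained from $\{f\le\varepsilon\}$ by attaching cells of dimension at least $d-1$. In particular $\{f\le\varepsilon\}$ is nonempty for every such $\varepsilon$, so $S\ne\emptyset$.

Since $S$ is a subcomplex, there is a deformation of $M$ that fixes $S$ and carries a neighbourhood of $S$ into $S$. For small $\varepsilon$, this neighbourhood contains $\{f\le\varepsilon\}$. A map $(D^i,\partial D^i)\to(M,S)$ with $i\le d-2$ can therefore be deformed, relative to the boundary, first into $\{f\le\varepsilon\}$ and then into $S$. ∎

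For $j\ge2$, the space $M_j$ is obtained from $M_{j-1}$ by attaching each face $N$ of rank $j$ along $N_{j-1}$. Proposition 2.1 applies to each such $N$, so $(M_j,M_{j-1})$ is $(j-2)$-connected. Using this for all $j>r$ proves Theorem A. ∎

## 3. Background

We use the following facts about isometric torus actions on orientable positively curved manifolds.

- Components of fixed sets of closed subgroups are orientable, totally geodesic and of even codimension [KWW1, §1].
- In even dimensions the torus has a fixed point (Berger; see [KWW1, §1]).
- Every fixed point component of an effective $T^4$-action is standard [Ni, Theorem A].

The next lemma is a reduction from [KWW1].

**Lemma 3.1.** *In the setting of Theorem B, let $N$ be a component of the fixed set of a closed subgroup of $T$. If $N$ has rank at most $d-4$, then $N$ is standard.*

*Proof.* Let $H$ be the kernel of the action on $N$. Then $\dim H\ge4$, and $H$ acts faithfully on $V=T_pM$ for $p\in N$. Among the finite subgroups of $H$ that are intersections of kernels of weights of $V$, choose a maximal one, $\Gamma$.

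Some $\dim H$ weights of $V^\Gamma$ have finite common kernel, and by maximality this kernel is $\Gamma$. So $H/\Gamma$ embeds in a torus of the same dimension and is itself a torus. It acts effectively on the component of $M^\Gamma$ containing $N$, with $N$ as a fixed point component. Apply Nienhaus's theorem to a generic $T^4\subset H/\Gamma$. ∎

Write $R=H^*(BT)$, and let $R^+$ be its ideal of elements of positive degree. We regard characters of $T$ as elements of $R^2$. For a subspace $W\subset R^2$, let $T_W$ be the subtorus whose Lie algebra is the annihilator of $W$. For a face $N$, define $W_N$ by requiring that $T_{W_N}$ be the identity component of the kernel of the action on $N$. Then $\dim W_N$ is the rank of $N$.

Two intersecting faces $N,N'$ lie in a smallest face, their *join*. It is a component of the fixed set of $T_{W_N+W_{N'}}$.

For a prime $\mathfrak p\subset R$, put $T_{\mathfrak p}=T_{\mathfrak p\cap R^2}$. Its codimension in $T$ is at most the height of $\mathfrak p$. The localization theorem [AP] gives
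$$H_T^*(X)_{\mathfrak p}\cong H_T^*(X^{T_{\mathfrak p}})_{\mathfrak p}.\tag{3.1}$$

Faces of rank zero are called *vertices*; they may have positive dimension. Faces of rank one are called *edges*; an edge may contain any number of vertices. The *weight* $\alpha_E$ of an edge $E$ is a generator of $W_E$. Distinct edges through a vertex have non-proportional weights. For an equivariant class $x$ and a vertex $F$, we write $x(F)\in R$ for the restriction of $x$ to a point of $F$.

## 4. The Euler characteristic

In this section $X$ is even-dimensional, orientable and positively curved. The $T$-action on $X$ is isometric but need not be effective. Every face $N$ contains a vertex, and $\chi(N)=\sum_{F\subset N}\chi(F)$, summed over vertices.

Let $N$ be a standard face of positive dimension. Its cohomology is generated in the even degree
$$e(N)=\dim N/(\chi(N)-1),$$
and $e(N)\le4$ if $\chi(N)\ge3$. A generator lifts to a class $x\in H_T^{e(N)}(N)$, which we also call a generator. The classes $1,x,\dots,x^{\chi(N)-1}$ form an $R$-basis of $H_T^*(N)$. In particular,
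$$e(N)\le j\quad\text{if a class in }H^j_T(N)\text{ generates the algebra }H_T^*(N^T)\otimes_R\operatorname{Frac}R.\tag{4.1}$$

For a standard edge $E$, we choose a generator $y$ pulled back from the cohomology equivariant under the circle $T/T_{W_E}$. Then $y|_F\in\mathbb Q[\alpha_E]\otimes H^*(F)$ for each vertex $F\subset E$.

**Lemma 4.1.** *Let $F\ne F'$ be vertices of a standard face $N$ with generator $x$, and suppose that the edges of $N$ are standard. Then*
$$x(F)-x(F')=c\prod_E\alpha_E^{e(E)/2},\qquad c\in\mathbb Q\setminus\{0\},$$
*where $E$ runs over the edges of $N$ containing $F$ and $F'$. In particular, $e(N)=\sum_Ee(E)$.*

*Proof.* Suppose $F$ and $F'$ lie in different components of $N^{T_{\mathfrak p}}$. By (3.1), evaluation at $F$ and $F'$ maps $H_T^*(N)_{\mathfrak p}$ onto $R_{\mathfrak p}\times R_{\mathfrak p}$. Since $x$ generates, $x(F)-x(F')\notin\mathfrak p$.

Taking $\mathfrak p=0$ shows that the difference is nonzero. Taking $\mathfrak p$ principal shows that each of its irreducible factors is the weight of an edge containing both vertices.

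Let $E$ be such an edge, with generator $y$. Then $y(F)-y(F')$ is a nonzero multiple of $\alpha_E^{e(E)/2}$. It divides $x(F)-x(F')$, because $x|_E$ is a polynomial in $y$. By (3.1), $y$ is a polynomial in $x|_E$ over $R_{(\alpha_E)}$. So the reverse divisibility holds in $R_{(\alpha_E)}$. ∎

**Proposition 4.2.** *Suppose that all faces of $X$ of rank at most two are standard.*

1. *If $X$ has at least two vertices, then any two lie on a common edge. The number $e(F,F')=\sum_{E\supset F\cup F'}e(E)$ has the same value $e(X)$ for all pairs $F\ne F'$, and*
$$\dim X=e(X)\,(\chi(X)-1).$$
2. *If $X$ has one vertex and rank at least two, then $\chi(X)=2$.*

*Proof.* (1) For a subspace $W\subset R^2$, let $e_W(F,F')$ be the part of the sum $e(F,F')$ with $\alpha_E\in W$. Suppose $\dim W\le2$, and let $N$ be the component of $X^{T_W}$ containing $F$. Lemma 4.1 gives
$$e_W(F,F')=\begin{cases}e(N)&\text{if }F'\subset N,\\0&\text{otherwise.}\end{cases}\tag{4.2}$$

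Two edges through a vertex lie in a face of rank at most two. By (4.2), lying on a common edge is therefore a transitive relation, and any two vertices of a face of rank at most two are related. Intersecting faces share a vertex. Since $X_2$ is connected by Theorem A, any two vertices are related.

Let $F,F',F''$ be distinct vertices, and let $\alpha$ be the weight of an edge joining $F'$ and $F''$. By (4.2), $e_W(F,F')=e_W(F,F'')$ whenever $\alpha\in W$ and $\dim W\le2$. Moreover,
$$e(F,F')=e_{\mathbb Q\alpha}(F,F')+\sum_{W\ni\alpha,\ \dim W=2}\big(e_W(F,F')-e_{\mathbb Q\alpha}(F,F')\big),\tag{4.3}$$
and likewise for $F''$. Hence $e(F,F')=e(F,F'')$, so all these numbers agree.

Now fix a vertex $F$. For a face $N\supset F$, put
$$D(N)=\dim N-\sum_{F'\ne F}\chi(F')\,e_{W_N}(F,F').$$
Decomposing the isotropy representation at $F$ shows that $D(N)-\dim F$ is a sum over the edges $E$ with $F\subset E\subset N$, each term depending only on $E$. If $N$ has rank one or two, (4.2) gives $D(N)=e(N)(\chi(F)-1)$.

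Choose an edge $E_0$ joining $F$ to another vertex. Every other edge through $F$ lies in exactly one rank two face $N\supset E_0$. Summing over these faces, and using (4.3) with $\alpha=\alpha_{E_0}$, we get
$$D(X)=D(E_0)+\sum_N\big(D(N)-D(E_0)\big)=e(X)(\chi(F)-1).$$
By definition, $D(X)=\dim X-e(X)(\chi(X)-\chi(F))$. The dimension formula follows.

(2) Choose faces $F\subsetneq E\subsetneq N$ of ranks $0,1,2$. All three have Euler characteristic $\chi(X)$, which is at least two because $E$ is standard of positive dimension. If $\chi(X)\ge3$, we would have even integers $2\le e(F)<e(E)<e(N)\le4$. This is impossible. ∎

Lemma 3.1 and Proposition 4.2 prove Theorem B(1).

## 5. Cohomology and signature

Let $X^n$ be orientable and positively curved, with an effective isometric $T$-action that has a fixed point. Assume that all faces of rank at most $s$ are standard. Here $s\le\dim T$, with $s\ge4$ if $n$ is even and $s\ge2$ if $n$ is odd.

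Put $P=H_T^*(X)$. Let $B\subset H_T^*(X^T)$ be the algebra of classes that extend over every edge, and let $\rho:P\to B$ be the restriction map.

**Proposition 5.1.**

1. *$B$ has an $R$-basis $1,x,\dots,x^k$, where $\deg x=e$ and $ke=n$. Either $k=1$ and $x\in\operatorname{im}\rho$, or $k\geq 2$ and $e\in\{2,4\}$. If $n$ is even, then $\chi(X)=k+1$.*
2. *Integration over $X$ extends to an $R$-linear map $B\to R$. We have $\int x^i=0$ for $i<k$, and $\gamma=\int x^k$ is a nonzero rational number.*
3. *$\rho$ is an isomorphism at every prime of height at most $s$. It is bijective in degrees $\le s-2$ and injective in degree $s-1$.*

*Proof.* **Step 1: faces of rank at most $s$ have free equivariant cohomology.**

This is clear for even $n$. Let $n$ be odd, and fix a vertex $F$. The fixed set of a torus in an odd-dimensional rational sphere is empty or an odd-dimensional rational sphere [AP].

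Suppose two faces $N\supset F$ and $N'$ of rank at most two meet. The fixed set of $T_{W_{N'}}$ in $N$ is connected, contains $F$ and meets $N'$. Hence $F\subset N'$.

By Theorem A, $X_2$ is connected and every face contains a face of rank at most one. So every face contains $F$, and $X^T=F$. A rational sphere with a fixed point has free equivariant cohomology, which completes this step.

**Step 2: the orbit filtration.**

The filtration by the sets $X_j$ gives a spectral sequence converging to $P$. Its columns are $\mathcal E_1^j=H_T^*(X_j,X_{j-1})$, which we grade by total degree, and $\mathcal E_2^0=B$. By [AFP, Theorem 1.2], which applies to any closed orientable $T$-manifold,
$$\mathcal E_2^j\cong\operatorname{Ext}_R^j(P,R)\quad\text{up to a shift of degree.}\tag{5.1}$$
In particular, $B$ is reflexive.

If $\mathfrak p$ has height at most $s$, then $P_{\mathfrak p}$ is free by (3.1) and Step 1. So $(\mathcal E_2^j)_{\mathfrak p}=0$ for $j>0$, and $\rho_{\mathfrak p}$ is an isomorphism. Consequently integration extends to $B$, with values in $\bigcap_{\operatorname{ht}\mathfrak p=1}R_{\mathfrak p}=R$.

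Let $\theta\in B^n$ be the restriction of the equivariant Thom class of a fixed point. Then $\int\theta=1$. Once (1) is proved, (2) follows from degree reasons and from expanding $\theta$ in the basis.

**Step 3: proof of (1) when $n$ is odd or $\chi(X)=2$.**

Here $B$ has rank two. Restriction to a fixed point splits it as $R\oplus B'$. The module $B'$ is reflexive of rank one, hence free, say on $u$. Write $\theta=a+bu$. Then $1=b\int u$, so $b$ is a unit. Take $x=\theta$.

**Step 4: proof of (1) when $n$ is even and $\chi(X)\ge3$.**

By Proposition 4.2 there are vertices $F_0\ne F_1$. Put $e=e(X)$.

Suppose $e\ge6$. Choose at most three edges through $F_0$ and $F_1$ with $\sum e(E)\ge6$, and form their join. If its Euler characteristic is two, join it with an edge from $F_0$ to a third vertex. The resulting face $N$ has rank at most four, so it is standard. But $\chi(N)\ge3$ and $e(N)\ge6$, a contradiction. Thus $e\in\{2,4\}$.

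Let $N_0$ be the join of all edges through $F_0$ and $F_1$. It has rank at most two. Call a face *good* if it contains $N_0$ and has rank at most four. By Lemma 4.1, a good face $N$ has $e(N)=e$. It therefore contains every edge of $X$ that joins two of its vertices.

A good face $N$ has a unique class $x_N\in H_T^e(N)$ with
$$x_N(F_0)=0,\qquad x_N(F_1)=\prod_{E\supset F_0\cup F_1}\alpha_E^{e(E)/2},$$
and this class is a generator. By uniqueness, these classes are compatible with inclusions of good faces.

For a vertex $F\neq F_0$, let $N_F$ be the join of $N_0$ with an edge from $F_0$ to $F$. Put $N_{F_0}=N_0$. Each $N_F$ has rank at most three and lies in every good face containing $F$. So there is a class $x\in H_T^e(X^T)$ that agrees with every $x_N$ on $N^T$. Taking joins shows that every edge, and every pair of vertices, lies in a good face. In particular, $x\in B$.

Let $\mathfrak p$ have height at most one and residue field $\Bbbk$. Then $B_{\mathfrak p}=\prod_QH_T^*(Q)_{\mathfrak p}$, where $Q$ runs over the components of $X^{T_{\mathfrak p}}$. Each factor
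$$H_T^*(Q)\otimes_R\Bbbk\cong H^*(Q)\otimes\Bbbk$$
is a local algebra. It is generated by $x$, by (3.1) applied to a good face containing $Q$. The residues of $x$ in different factors are different, by the first paragraph of the proof of Lemma 4.1 applied to a good face.

By the Chinese remainder theorem, $x$ generates $B\otimes_R\Bbbk$, an algebra of dimension $k+1=\chi(X)$. By Nakayama's lemma, $1,x,\dots,x^k$ is a basis of $B_{\mathfrak p}$. The coefficients of an element of $B$ in this basis lie in every such $R_{\mathfrak p}$, hence in $R$. Finally, $ke=n$ by Proposition 4.2.

**Step 5: proof of (3).**

By Step 2, the kernel and cokernel of $\rho$ have support of codimension greater than $s$. So $\operatorname{Ext}^j_R(-,R)$ vanishes on both for $j\le s$. Since $B$ is free, the long exact sequences give $\operatorname{Ext}_R^j(P,R)=0$ for $1\le j\le s-1$. Thus $\mathcal E_2^j=0$ for these $j$.

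For $j>s$, the pair $(X_j,X_{j-1})$ is $(s-1)$-connected by Section 2. So $\mathcal E_1^j$ vanishes in degrees $\le s-1$.

The same holds for $j=s$. Indeed, let $N$ be a face of rank $j$ with $1\le j\le s$. By Step 1 and (5.1) for $N$, the map
$$H_T^{i-1}(N_{j-1},N_{j-2})\to H_T^i(N,N_{j-1})$$
is onto, where $N_{-1}=\emptyset$. Induction on $j$ shows that the target vanishes for $i<j$.

Hence $\mathcal E_2$ is concentrated in column zero in total degrees $\le s-1$. This proves (3). ∎

Let $C$ be the sphere or projective space with $H^*(C)=B/R^+B=\mathbb Q[x]/(x^{k+1})$.

The Serre spectral sequence of $T\to ET\times X\to ET\times_TX$ converges to $H^*(X)$. Its second page is the Koszul complex $P\otimes H^*(T)$, so its third page is
$$\operatorname{Tor}^R(P,\mathbb Q).\tag{5.2}$$
Compare this with the Koszul complex of $B$, whose cohomology is $H^*(C)$, lying in the bottom row. By Proposition 5.1(3), the map from (5.2) to $H^*(C)$ is bijective in total degrees $\le s-2$ and injective in total degree $s-1$. So (5.2) lies in the bottom row in these degrees, and
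$$H^*(X)\cong H^*(C)\quad\text{as rings in degrees}\le s-2,\qquad b_{s-1}(X)\le b_{s-1}(C).\tag{5.3}$$

### Proof of Theorem B(2a), (2b) and (3)

Suppose $n$ is odd. Some subtorus $T^{d-1}$ has a fixed point, and Lemma 3.1 lets us take $s=d-5$ for its action. Then $C=S^n$, and (5.3) gives (2b). All other assertions of (2) and (3) are trivial in odd dimensions.

Suppose $n$ is even, and take $s=d-4$. Proposition 5.1 and (5.3) give the Euler characteristic and (2b). If $d\ge10$, then $x$ lies in the image of $\rho$. It restricts to a class in $H^e(M)$ whose $k$-th power is nonzero, which proves (3).

For the signature, let $4\mid n$. Evaluate polynomials in $R$ at a generic integral element of $\mathfrak t$. This identifies $B\otimes_R\mathbb R$ with $H^*(M^T;\mathbb R)$. By the localization formula, the form $\int ab$ becomes
$$\sum_F\int_Fab\,\epsilon_F^{-1},$$
where $\epsilon_F$ is the evaluated equivariant Euler class of the normal bundle of $F$.

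Orient the normal bundles so that the chosen circle has positive rotation numbers, and orient the vertices compatibly. Then $\epsilon_F$ is a positive number plus a nilpotent class. Deforming the nilpotent part to zero keeps the form nondegenerate. So its signature is $\sum_F\sigma(F)$, which equals $\sigma(M)$ by the signature formula for circle actions [HBJ].

In the basis $1,x,\dots,x^k$, the matrix of the form vanishes above the antidiagonal and equals $\gamma$ on it. Its signature is therefore $\pm1$ for even $k$ and $0$ for odd $k$. Thus $\sigma(M)=\pm\sigma(C)$. ∎

## 6. Pontryagin numbers

Let $n$ be even and $d\ge8$. If $C=S^n$, then $B^i=R^i$ for $i<n$, so all decomposable Pontryagin numbers vanish. The remaining one vanishes by the signature theorem.

Assume from now on that $\chi(M)\ge3$. We may rescale $x$ and add an element of $R^e$ to it. By Step 4, $x$ extends uniquely over each edge, and the formula of Lemma 4.1 holds for any two vertices of $M$. By (4.1), $e(E)\le e$ for every edge $E$.

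### 6.1. A normal form for $x$

**Lemma 6.1.** *After normalizing $x$, there are $w_F\in R^2$ and classes $z_F$ generating the rings $H^*(F)$ such that the following hold.*

- *If $e=2$, then $x|_F=w_F+z_F$ with $z_F\in H^2(F)$. The differences $w_F-w_{F'}$ span $R^2$.*
- *If $e=4$, then $x(F)=w_F^2$, and the $w_F$ span $R^2$. If $w_F\ne0$, then $x|_F=(w_F+z_F)^2$ with $z_F\in H^2(F)$. If $w_F=0$, then $x|_F=z_F\in H^4(F)$.*

*Proof.* Let $W$ be spanned by the weights of the edges that join distinct vertices. The component of $M^{T_W}$ containing the vertices has the same invariants $e$ and $\chi$ as $M$. By Proposition 4.2 it equals $M$, so $W=R^2$. This gives the spanning assertions. The classes $z_F$ will generate $H^*(F)$ because $x$ generates after tensoring with $\operatorname{Frac}R$. The case $e=2$ is now immediate.

Let $e=4$. Put $q_F=x(F)$, with $q_{F_0}=0$. The *support* of a quadratic form $q$ is the smallest $U\subset R^2$ with $q\in\operatorname{Sym}^2U$. All differences $q_F-q_{F'}$ have rank at most two, and the supports of the $q_F$ span $R^2$. We first arrange that every $q_F$ has rank at most one.

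Suppose some support is a plane. Any two planar supports meet, and each one-dimensional support lies in every planar one. The planes span a space of dimension greater than three, so they contain a common line $\mathbb Qu$. The forms of rank at most one are then multiples of $u^2$.

For $q=au^2+2buv+gv^2$ of rank two, put $\kappa(q)=g/(ag-b^2)$. If $q$ and $q'$ have different planar supports, the determinant of $q-q'$ in the basis $u,v,v'$ is
$$g(a'g'-b'^2)-g'(ag-b^2).$$
It must vanish, so $\kappa$ takes the same value on all $q_F$ of rank two.

If $\kappa=0$, then $u$ divides every $q_F$, so all vertices lie on one edge $E$ of weight $u$. The class $x|_E$ is a polynomial of degree at most two in the generator of $E$. This puts all supports in one plane, a contradiction. So $\kappa\ne0$, and after subtracting $u^2/\kappa$ from $x$, every $q_F$ has rank at most one.

Write $q_F=c_Fv_F^2$. The differences factor over $\mathbb Q$, so $c_F/c_{F'}$ is a square whenever $v_F$ and $v_{F'}$ are independent. After rescaling $x$, we get $q_F=w_F^2$.

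Let $w=w_F\ne0$, and choose $F'$ with $w'=w_{F'}$ independent of $w$. The edge $E$ of weight $w-w'$ joining $F$ and $F'$ has $e(E)=2$. Normalize its generator by $y(F)=0$ and $y(F')=w'-w$. Write $x|_E=w^2+ay+by^2$ with $a\in R^2$ and $b\in\mathbb Q$. Evaluation at $F'$ gives
$$a=(1+b)w+(1-b)w'.$$
Put $z_F=y|_F$. If $z_F=0$, we are done. Otherwise the line $\mathbb Qa$ is determined by $x|_F$. Varying $F'$ shows that $a\in\mathbb Qw$. So $b=1$ and $a=2w$, as required.

Finally let $w_F=0$. Every other vertex $F'$ is joined to $F$ by an edge $E$ of weight $w'$ with $e(E)=4$. So $x|_F\in\mathbb Q[w']\otimes H^*(F)$. Two independent choices of $w'$ give $x|_F\in H^4(F)$. ∎

### 6.2. The isotropy representations

Let $\Omega$ be the multiset containing each $w_F$ with multiplicity $\chi(F)$. If $e=4$, also include each $-w_F$ with multiplicity $\chi(F)$.

The *model weights* at $F$ are the elements $w_F-\omega$ for $\omega\in\Omega$, with one copy of $0$ removed. If $e=4$, one copy of $2w_F$ is removed as well. These are the isotropy weights of a linear action on $C$. The *true weights* at $F$ are the $n/2$ weights of the isotropy representation, including zeros. Both are taken up to sign.

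Let $\pi_j\in B^{4j}$ be the sum of the $2j$-th powers of the equivariant Pontryagin roots of $M$. Define
$$\hat\pi_j=\sum_{\omega\in\Omega}(x-\omega)^{2j}\quad(e=2),\qquad \hat\pi_j=\sum_{\omega\in\Omega}(\sqrt x-\omega)^{2j}-(4x)^j\quad(e=4).$$
These are polynomials in $x$. The values $\pi_j(F)$ and $\hat\pi_j(F)$ are the sums of the $2j$-th powers of the true and model weights, respectively.

**Proposition 6.2.** *After rescaling $x$, the true and model weights agree at every vertex.*

*Proof.* Let $\Lambda\subset R^2$ be a finitely generated subgroup. Consider the common kernel of the characters of $T$ that lie in $\Lambda$, and let $N_\Lambda(F)$ be its fixed point component containing $F$. Write $F\sim_\Lambda F'$ if $F'\subset N_\Lambda(F)$.

The number of true weights at $F$ lying in $\Lambda$ is $t_F(\Lambda)=\frac12\dim N_\Lambda(F)$. Let $m_F(\Lambda)$ be the corresponding number of model weights. These counts for cyclic $\Lambda$ determine the weights up to sign. They agree for $\Lambda=0$ by Lemma 6.1.

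By Lemma 3.1, Proposition 4.2 applies to each $N=N_\Lambda(F)$. We note two consequences.

- **(i)** If $F\sim_\Lambda F'$ and $F\ne F'$, then $F\sim_{\Lambda\cap\mathbb Q\alpha_E}F'$ for some edge $E$ of $M$ joining them.
- **(ii)** If $N$ lies in an edge $E$, then $\dim N\le e(E)(\chi(N)-1)$, with equality if $e(E)=2$. This follows from (4.1), applied to the restriction of a generator of $E$.

*Step 1: normalization.* Call elements of $\Omega$ independent if they are affinely independent (for $e=2$) or linearly independent (for $e=4$). Write $F_\omega$ for the vertex belonging to $\omega$. For an independent pair, put
$$I(\omega,\omega')=\{\lambda\in\mathbb Q_{>0}:F_\omega\sim_{\mathbb Z\lambda(\omega-\omega')}F_{\omega'}\}.$$
This set is nonempty and closed under division by positive integers. It has a largest element, because each such $\lambda(\omega-\omega')$ divides one of the finitely many nonzero true weights.

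Let $\omega,\omega',\omega''$ be independent, and take $\lambda\in I(\omega,\omega')$ and $\nu\in I(\omega',\omega'')$. Applying (i) to
$$\Lambda=\mathbb Z\lambda(\omega-\omega')+\mathbb Z\nu(\omega'-\omega'')$$
gives $\operatorname{lcm}(\lambda,\nu)\in I(\omega,\omega'')$. Hence $I(\omega,\omega')\subset I(\omega,\omega'')$, and equality holds by symmetry.

Since $d\ge8$, any two independent pairs are connected by such exchanges. So all the sets $I$ coincide, and they are closed under least common multiples. After rescaling $x$, they equal $\{1,\frac12,\frac13,\dots\}$. Thus, for independent $\omega,\omega'$ and any $\Lambda$,
$$F_\omega\sim_{\Lambda\cap\mathbb Q(\omega-\omega')}F_{\omega'}\iff\omega-\omega'\in\Lambda.\tag{6.1}$$

*Step 2: edges with $e(E)=2$.* Fix $F$, put $w=w_F$, and let $\Lambda\neq0$ be cyclic. If $e=4$, assume that $w\ne0$ and $\Lambda\not\subset\mathbb Qw$.

An edge $E\supset F$ with weight in $\mathbb Q\Lambda$ has $e(E)=2$. Indeed, suppose $e(E)=4$. Then $2wz_F+z_F^2\in\mathbb Q[\alpha_E]\otimes H^*(F)$, and $w_{F'}^2-w^2\in\mathbb Q\alpha_E^2$ for every other vertex $F'\subset E$. Since $\chi(E)\ge2$, one of these conditions forces $\alpha_E\in\mathbb Qw$, contrary to assumption.

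Now (ii) and (6.1) give
$$t_F(\Lambda)=\chi(N_\Lambda(F))-1=m_F(\Lambda).$$
This also holds if there is no such edge, since then $N_\Lambda(F)=F$. The proof is complete for $e=2$. For $e=4$, the weights at $F$ agree off the line $\mathbb Qw$. Assume $e=4$ from now on.

*Step 3: a vertex $F_*$ with $w_{F_*}=0$, if there is one.* Suppose $F\sim_{\mathbb Z\lambda w}F_*$, where $w=w_F\ne0$. Choose $F'$ with $w'$ independent of $w$, and choose $\nu$ with $F'\sim_{\mathbb Z\nu w'}F_*$. By (i) and (6.1), one of $w\pm w'$ lies in $\mathbb Z\lambda w+\mathbb Z\nu w'$. So $w\in\mathbb Z\lambda w$.

Thus $F\sim_\Lambda F_*$ implies $w_F\in\Lambda$. By (ii), for cyclic $\Lambda$,
$$t_{F_*}(\Lambda)\le2\big(\chi(N_\Lambda(F_*))-1\big)\le m_{F_*}(\Lambda).\tag{6.2}$$

Write $\hat\pi_1-\pi_1=q+cx$ with $q\in R^4$ and $c\in\mathbb Q$. By Step 2, $q\in\mathbb Qw_F^2$ for every $w_F\ne0$. So $q=0$, and the true and model weights at $F_*$ have the same sum of squares.

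On each line containing weights at $F_*$, choose $\alpha$ dividing all true and model weights on that line. Use the identity $a^2=\sum_{j\mid a}J_2(j)$, where $J_2>0$ is Jordan's totient. It gives
$$0=\sum_\alpha\sum_{j\ge1}J_2(j)\,\big(m_{F_*}-t_{F_*}\big)(\mathbb Zj\alpha)\;\alpha^2 .$$
Every term is a nonnegative quadratic form, so every term vanishes. Hence the weights at $F_*$ agree, and equality holds in (6.2). It follows that, for all $\Lambda$,
$$F\sim_\Lambda F_*\iff w_F\in\Lambda.\tag{6.3}$$

*Step 4: the remaining weights.* Let $w=w_F\ne0$ and $\lambda\in\mathbb Q_{>0}$. Choose $F'$ with $w'$ independent of $w$. Put $\Lambda=\mathbb Z\lambda w+\mathbb Z(w-w')$ and $N=N_\Lambda(F)$. Then $F'\subset N$.

Every nonzero $w_{F''}$ is independent of $w$ or of $w'$. By (i), (6.1) and (6.3), a vertex $F''$ therefore lies in $N$ exactly when one of $w\pm w_{F''}$ lies in $\Lambda$.

Counting the edges of $N$ that join $F$ and $F'$ shows that $e(N)=4$ if $2w\in\Lambda$, and $e(N)=2$ otherwise. In both cases
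$$t_F(\Lambda)=\tfrac12e(N)(\chi(N)-1)=m_F(\Lambda).$$
The weights off $\mathbb Qw$ already agree. So the counts also agree for $\Lambda\cap\mathbb Qw=\mathbb Z\lambda w$. ∎

### 6.3. The characteristic classes

**Lemma 6.3.** *Let $\mathcal A$ be a finite set of pairwise non-proportional real linear forms, spanning a space of dimension at least three. If $h=\sum_{\alpha\in\mathcal A}c_\alpha\alpha^D$ is divisible by every $\alpha\in\mathcal A$, then $h=0$.*

*Proof.* Suppose $h\ne0$, so that $D\ge|\mathcal A|$. Put $\Sigma=\{\alpha:c_\alpha\ne0\}$. There are $\alpha\in\mathcal A$ and $\beta\in\Sigma\setminus\{\alpha\}$ whose span contains no further element of $\Sigma$. If $\Sigma$ spans at least three dimensions, this is the Sylvester–Gallai theorem. Otherwise, take $\alpha$ outside the span of $\Sigma$.

On $\ker\alpha$, no other element of $\Sigma\setminus\{\alpha\}$ is proportional to $\beta$. The $D$-th powers of at most $D+1$ pairwise non-proportional linear forms are linearly independent. So $h$ does not vanish on $\ker\alpha$, a contradiction. ∎

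**Proposition 6.4.** *We have $\pi_j=\hat\pi_j$ in $B$ for all $j\geq1$.*

*Proof.* Write $\pi_j-\hat\pi_j=\delta(x)$ with $\delta\in R[\xi]$ homogeneous, and assume $\delta\neq0$ as a polynomial. By Proposition 6.2, each $x(F)$ is a root of $\delta$. Fix $F$, and write
$$\delta(\xi)=(\xi-x(F))^ig(\xi),\qquad i\ge1,\quad g(x(F))\ne0.$$
If $z_F^i=0$, then $\delta(x)|_F=0$.

Suppose $z_F^i\ne0$, and let $h\in R$ be the coefficient of $z_F^i$ in $\delta(x)|_F$. By Lemma 6.1, $h=(2w_F)^ig(x(F))$ if $e=4$ and $w_F\ne0$, and $h=g(x(F))$ otherwise. So $h\ne0$. Each $x(F)-x(F')$ divides $g(x(F))$, so every nonzero weight at $F$ divides $h$. In particular, $h$ has positive polynomial degree $D$.

Splitting $TM|_F$ into weight bundles writes $\pi_j|_F$ as a sum of terms in $\mathbb Q[\alpha]\otimes H^*(F)$, where $\alpha$ runs over the weights at $F$. By Lemma 6.1, the same is true of $\hat\pi_j|_F$. Thus $h$ is a linear combination of $D$-th powers of these weights. This contradicts Lemma 6.3.

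So $\delta(x)$ vanishes on every vertex. ∎

**Proof of Theorem B(2c).** Modulo $R^+B$, we now have $\pi_j=(k+1)x^{2j}$ if $e=2$, and $\pi_j=(2k+2-4^j)x^j$ if $e=4$. These are the corresponding classes of $\mathbb{CP}^k$ and $\mathbb{HP}^k$. Integration vanishes on the degree $n$ part of $R^+B$. So the Pontryagin numbers of $M$ are $\gamma$ times those of $C$.

If $k$ is even, the signature theorem and (2a) give $\gamma=\pm1$. If $C=\mathbb{CP}^k$ with $k$ odd, all Pontryagin numbers vanish. ∎

**Proof of Corollary C.** (1) We may assume $4\mid n$. By Lichnerowicz's theorem, $\hat A(M)=0$. Since $\hat A(\mathbb{CP}^{n/2})\ne0$, Theorem B(2c) shows that $C$ is a sphere or a quaternionic projective space. These have constant elliptic genus [HiS], and hence so does $M$.

(2) By Synge's theorem, $N$ is simply connected. Since $\chi(N)^2\ne2$, the model $C$ of $N\times N$ is a projective space. By Theorem B(2b), the first nonzero Betti number of $N\times N$ in positive degree equals one. By the Künneth formula, it is even. ∎

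## 7. Proof of Theorem D

We use two further results.

- **Wilking's connectedness lemma** [Wi, Theorem 2.1]. The inclusion of a closed totally geodesic submanifold of codimension $c$ in a positively curved $m$-manifold is $(m-2c+1)$-connected.
- **The bound of [MRRW].** Fix $0<\delta<\frac12$. Binary codes of length $\ell$ and minimum distance at least $\delta\ell$ have rate at most $h_2\big(\frac12-\sqrt{\delta(1-\delta)}\big)+o(1)$ as $\ell\to\infty$, where $h_2$ is the binary entropy. For $\delta=0.285$, the entropy term is less than $0.281$.

Suppose $M$ is not standard. Among the nonstandard components of fixed sets of closed subgroups of $T$, choose one, $X^m$, of least dimension. By Lemma 3.1, its rank is at least $d-3$. Divide by the kernel of the action on $X$, and pass to a codimension one subtorus if necessary. We obtain an effective $T^r$-action on $X$ with a fixed point, where for large $n$
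$$r\ge d-4\ge0.142\,n\ge0.142\,m.$$

By minimality, Proposition 5.1 applies with $s=r-1$. Since $s\ge6$, the map $\rho$ is onto. Lifting $x$ and taking its powers splits $P$ as an $R$-module:
$$P=B\oplus\tau,\qquad\tau=\ker\rho.$$
The module $\tau$ vanishes at all primes of height less than $r$, so it is finite-dimensional. It is nonzero, since otherwise $H^*(X)=B/R^+B$ and $X$ would be standard. Let $a$ and $a'$ be its lowest and highest nonzero degrees. Proposition 5.1(3) gives $a\ge r-1>4$.

The page (5.2) is $H^*(C)\oplus\operatorname{Tor}^R(\tau,\mathbb Q)$. The first summand injects into $H^*(X)$, because $\int x^k\ne0$. The second lies in total degrees from $a$ to $a'+r$. Its two extreme parts survive:

- The part $\tau^a$ lies in the bottom row. Nothing can hit it, because everything of lower total degree also lies in the bottom row.
- The part $\tau^{a'}\otimes H^r(T^r)$ lies in the top row. Its differentials could only hit the summand $H^*(C)$, which survives.

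Hence $b_i(X)=b_i(C)$ for $i<a$, while $b_i(X)>b_i(C)$ for $i=a$ and for $i=a'+r$. Poincaré duality gives $m-a'-r\ge a$. Therefore
$$a\le\tfrac12(m-r)\le0.429\,m.$$

At a fixed point, the isotropy representation of $\mathbb Z_2^r\subset T^r$ defines a binary linear code of length $\lfloor m/2\rfloor\ge r$ and rate at least $0.284$. For large $n$, this code has a nonzero word of relative weight less than $0.285$. So some involution has a fixed point component $X'\subset X$ of codimension $c<0.285\,m$.

By minimality, $X'$ is standard. Since $m-2c+1>0.43\,m>a$, the manifolds $X$ and $X'$ have the same Betti numbers in degrees $\le a$, and $a<\dim X'$.

It follows that $b_a(X')=1$ and $b_a(C)=0$. So $X'$ is a rational projective space, with generator in a degree $e'\in\{2,4\}$ dividing $a$. Since $e'<a$, we have $b_{e'}(C)=b_{e'}(X)=1$. Thus $C$ is a projective space whose generator has degree dividing $a$. This gives $b_a(C)=1$, a contradiction. ∎
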